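\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}

\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\tri}{\triangleright}

\title{The number of derivatives needed for exactly volume-preserving integrators on manifolds and Lie groups}
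\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Aromatic Lie-group methods use derivatives of a divergence-free vector field to preserve volume up to a prescribed power of the timestep. In this paper, we determine, up to a constant factor, how many derivatives are needed to preserve volume exactly. On every manifold of dimension $d$ with a volume form, the answer is of order $\log\log d$. We prove that a volume-preserving integrator with finitely many stages uses derivatives of order at least $(\frac12-o(1))\log_2\log_2 d$, whatever its number of stages and without any equivariance assumption. Conversely, we construct volume-preserving methods with a single stage and derivatives of order $O(\log\log d)$. On compact simple Lie groups, they are Lie-group methods with three exponentials. In $\R^d$, our bounds are asymptotically within a factor two.
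\end{abstract}

\section{Introduction}

The flow of a divergence-free vector field preserves volume, and it is an old problem of geometric integration to find discretisations with the same property \cite{Hairer06}. Runge-Kutta methods fail to do so \cite{Feng95}, as do all B-series methods other than the exact flow \cite{Chartier07,Iserles07}. The classical volume-preserving schemes rely on splittings or generating functions \cite{Feng95,Quispel95,Shang94}, and they need exact integrals of the vector field. Aromatic B-series \cite{MuntheKaas16,Bogfjellmo19} offer another route, where the method uses derivatives of the vector field. The divergence-free aromatic series are described in \cite{Laurent23,Dotsenko24} (see also \cite{Zhu26}). The work \cite{Laurent23} also shows that aromatic Runge-Kutta methods cannot preserve volume, and it asks for a volume-preserving method whose complexity does not depend on the dimension. On manifolds, Busnot Laurent, Munthe-Kaas and Venkatesh \cite{Busnot26} recently used planar aromatic trees to design Lie-group methods that are divergence-free up to orders three and four. They leave exact preservation open, on Lie groups as on general manifolds.

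In this paper, we consider all one-step methods that evaluate the vector field and its derivatives up to some order $r$ at finitely many stages, and combine these data through arbitrary smooth, possibly implicit, formulas. Given a manifold $\MM$ of dimension $d$ with a volume form, let $r_*(\MM)$ be the least $r$ for which such a method preserves volume for all divergence-free vector fields. Our main result, Theorem \ref{thm:main}, gives
\[
\Big(\frac12-o(1)\Big)\log_2\log_2 d\;\le\; r_*(\MM)\;\le\; 6\log_2\log_2 d+39,
\]
uniformly in $\MM$. The lower bound holds for any number of stages, whereas the upper bound is attained with one stage. The upper bound improves to $2\log_2\log_2 d+O(1)$ on compact simple Lie groups, where it is attained by a Lie-group method, and to $\lceil\log_2\log_2 d\rceil+3$ in $\R^d$.

The double logarithm has the same origin in both bounds. A defect of volume can be corrected exactly along two fixed vector fields. A defect in the direction of a Lie bracket can be moved onto the two factors of the bracket at the cost of one derivative, and each round of brackets roughly squares the number of available directions. For the lower bound, we linearise an arbitrary method with respect to the vector field and obtain a matrix of differential operators. We show that its terms of highest order have small rank, and that this rank grows at most polynomially each time the order decreases by one. Consistency then forces $d$ to be at most doubly exponential in $r$.

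Several ingredients come from other contexts. The study of a hypothetical integral-free formula through its highest derivatives goes back to Hilbert \cite{Hilbert12}. We also use a decomposition of polynomial matrices from \cite{Efremenko17} and Buchberger's argument for Gr\"obner bases \cite{Cox15}. The correction of a Jacobian along a fixed direction appears in \cite{Quispel95}, where it requires an integral. The bracket identity that replaces this integral is an instance of Gromov's algebraic inversion of underdetermined operators \cite[Sect.\ 2.3.8]{Gromov86}, and it underlies Rumin's complex in the contact case \cite{Rumin94}.

The paper has the following structure. Section \ref{sec:operators} gathers the algebraic tools. Section \ref{sec:pairs} introduces volume-preserving pairs and bounds their dimension in terms of their order. In Section \ref{sec:methods}, we define the class of integrators, state the main theorem and prove the lower bound. The methods are constructed in Section \ref{sec:construction}, and Section \ref{sec:conclusion} presents open questions.

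\section{Differential operators, ranks and divergence}
\label{sec:operators}

This section provides estimates on matrices of differential operators. Their common feature is that they do not depend on the dimension $d\ge2$.

\subsection{Ranks and symbols}

Let $K\supset\R$ be a field with commuting $\R$-linear derivations $D_1,\dots,D_d$ and elements $z^1,\dots,z^d$ such that $D_az^b=\delta_a^b$. Let $\DD=K[D_1,\dots,D_d]$ be the ring of differential operators and $\DD_k$ the space of operators of order at most $k$, with $\DD_{-1}=0$. Spaces of operators are viewed as right $K$-vector spaces. The symbol $\sigma_k(L)$ of a matrix $L$ of order at most $k$ is a matrix of homogeneous polynomials of degree $k$ in $p=(p_1,\dots,p_d)$. We write $\sigma(L)$ when $k=\ord L$.

The ring $\DD$ is a Noetherian domain, so that it has a skew field of fractions \cite{McConnell01}. The rank $\rk$ of a matrix of operators is taken over this skew field, and the rank of a symbol is taken over $K(p)$. By a \emph{module} we mean a right submodule of the space of columns $\DD^d$. The divergence is the row $\Div=(D_1,\dots,D_d)$, and we have
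\begin{equation}\label{eq:split}
\DD=K\oplus\Div\circ\,\DD^d .
\end{equation}

\begin{definition}
For $j\ge-1$, the rank above order $j$ of a matrix $L$ is
\[
\rk_j(L)=\min\{\rk(L-L_0):\ \ord L_0\le j\}.
\]
\end{definition}

The function $\rk_j$ is subadditive, and $\rk_j\le\rk_{-1}=\rk$.

\begin{lemma}\label{lem:symbols}
The symbols of the elements of a module $\PP$ of rank $m$ span a space of dimension $m$ over $K(p)$. In particular $\dim_K(\PP\cap K^d)\le m$, and $\rk\sigma_k(L)\le\rk L$ for every matrix $L$ of order at most $k$.
\end{lemma}

\begin{proof}
The module $\PP$ contains a free module of rank $m$ and projects injectively on $m$ suitable coordinates. Hence $\dim_K(\PP\cap\DD_k^d)=mk^d/d!+O(k^{d-1})$. The same argument applies to the graded $K[p]$-module of symbols of $\PP$, whose part of degree at most $k$ has the same dimension. The two ranks are therefore equal.
\end{proof}

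The first part of the next lemma is essentially \cite[Lemma 3.3]{Efremenko17}.

\begin{lemma}\label{lem:peeling}
\begin{enumerate}[label=(\roman*)]
\item If $\ord L\le k$ and $\rk\sigma_k(L)\le m$, then $L$ is the sum of a matrix of order at most $k-1$ and of at most $(k+1)m$ products $P\phi$ of a column and a row with $\ord P+\ord\phi\le k$. In particular $\rk_{k-1}(L)\le(k+1)m$.
\item If $\PP$ is a module of rank $m$, there are at most $(k+2)!\,m$ columns $P_i$ such that $\PP\cap\DD_k^d\subset\sum_iP_i\DD_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $\sigma_k(L)=BC$, where $B$ consists of at most $m$ columns of $\sigma_k(L)$ and $C$ has rational entries. Choose $p_0\in\R^d$ where $C$ is regular. Let $B_l$ and $C_l$ be the homogeneous terms of the Taylor expansions of $B(p_0+p)$ and $C(p_0+p)$. Comparing the terms of degree $k$ gives $\sigma_k(L)=\sum_{l=0}^kB_lC_{k-l}$. It remains to lift the columns of $B_l$ and the rows of $C_{k-l}$ to operators.

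(ii) Let $L$ be a matrix whose columns form a basis of $\PP\cap\DD_k^d$. By Lemma \ref{lem:symbols} we can apply (i), and the remainder has rank at most $(k+2)m$. We iterate down to order zero. This writes $L$ as a sum of at most $(k+2)!\,m$ products $P_i\phi_i$ with $\ord\phi_i\le k$.
\end{proof}

\subsection{Symbols of divergences}

A sum of divergences can have low order because of cancellations. The following proposition counts the symbols that arise in this way.

\begin{proposition}\label{prop:count}
Let $\PP_0,\dots,\PP_n$ be modules of ranks at most $m_0,\dots,m_n$, and let
\[
\NN=\sum_\nu\Div\circ\,(\PP_\nu\cap\DD_\nu^d),\qquad G=\max_\nu\big(4(\nu+2)!\,m_\nu\big)^{2^\nu}.
\]
There are a space $\cA$ of linear forms and a space $\QQ$ of quadratic forms in $K[p]$ such that $\dim\cA+\dim\QQ\le G$ and
\[
\sigma_1(\NN\cap\DD_1)\subset\cA,\qquad\sigma_2(\NN\cap\DD_2)\subset\QQ+\cA K[p].
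\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:peeling}, $\NN\subset\sum_RR\,\DD_{\nu(R)}$ for a finite family of operators $R\in\Div\circ\,\DD^d$ with labels $\nu(R)$. The number $\mu_\nu$ of those with label $\nu$ is at most $(\nu+2)!\,m_\nu$. Set $\NN_\nu=\sum_{\nu(R)\ge\nu}R\,\DD_{\nu(R)-\nu}$, and order the monomials $D^\alpha$ by degree and then lexicographically.

We construct by descending induction finite sets $\HH_\nu$ of monic operators $H$, with labels $\nu(H)\ge\nu$ and $H\in\NN_{\nu(H)}$. We call $HD^\alpha$ a \emph{$\nu$-product} if $|\alpha|\le\nu(H)-\nu$. Such a product lies in $\NN_\nu$. We require that every leading monomial of an element of $\NN_\nu$ be the leading monomial of a $\nu$-product. It follows that each element of $\NN_\nu$ is a linear combination of $\nu$-products whose leading monomials do not exceed its own.

We start from $\HH_{n+1}=\emptyset$. Assume that $\HH_\nu$ is constructed. Then $\NN_{\nu-1}$ is spanned by the $(\nu-1)$-products formed from $\HH_\nu$ and by $\mu_{\nu-1}$ further operators. For two distinct elements $H,H'$ of $\HH_\nu$, let $S=HD^\alpha-H'D^{\alpha'}$, where $\alpha,\alpha'$ are minimal such that the leading monomials cancel. Select one $(\nu-1)$-product for each leading monomial that occurs. Let $W$ be the span of the selected products and of the operators $S$.

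We claim that every $(\nu-1)$-product lies in $W$, and we argue by induction on its leading monomial. If the product is not selected, it differs from a selected one by some $\pm SD^\gamma$. If $\gamma=0$, we are done. Otherwise $SD^\gamma=S'D_a$, where $S'$ is a difference of two $\nu$-products. We expand $S'\in\NN_\nu$ in $\nu$-products as above and multiply by $D_a$. This expresses $SD^\gamma$ through $(\nu-1)$-products with smaller leading monomials, which proves the claim.

The number of leading monomials of $\NN_{\nu-1}$ equals its dimension. Hence at most $\binom{|\HH_\nu|}{2}+\mu_{\nu-1}$ of them are missing. We obtain $\HH_{\nu-1}$ by adding one operator with label $\nu-1$ for each missing monomial. Thus $|\HH_{\nu-1}|\le|\HH_\nu|^2+\mu_{\nu-1}$, and $|\HH_\nu|\le\frac12G^{2^{-\nu}}$ by induction.

By \eqref{eq:split}, no element of $\HH_0$ has order zero. We take for $\cA$ and $\QQ$ the spans of the symbols of the elements of $\HH_0$ of orders one and two.
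\end{proof}

\subsection{Bilinear operators}

Let $w_1,w_2$ be scalar differential indeterminates and let $\BB$ be the space of expressions $\gamma(w_1,w_2)=\sum c_{\alpha\alpha'}D^\alpha w_1D^{\alpha'}w_2$ with coefficients in $K$. For a module $\PP$, we write $\PP\BB\subset\BB^d$ for the set of sums of terms $P\gamma$ with $P\in\PP$ and $\gamma\in\BB$. Setting $w_1=1$ maps $\PP\BB$ to $\PP$.

For $p\in\R^d$, let $t=p\cdot z$ and define
\[
\Delta_1^p\gamma=\gamma(tw_1,w_2)-t\gamma(w_1,w_2),\qquad
\Delta_2^p\gamma=\gamma(w_1,tw_2)-t\gamma(w_1,w_2).
\]
On the polynomial $\sum c_{\alpha\alpha'}q_1^\alpha q_2^{\alpha'}$, the map $\Delta_i^p$ acts as the derivative with respect to $q_i$ in the direction $p$. These maps commute, and $\Delta_i^p$ lowers the order in $w_i$. The difference $\Delta_1^p-\Delta_2^p$ commutes with the action of $\DD$.

\begin{lemma}\label{lem:commutators}
Let $\PP$ be a module generated in order at most $r$, and let $\PP^p=\sum_{k=0}^rt^k\PP$. Then $\PP^p$ is generated in order at most $r$, its rank is at most $(r+1)\rk\PP$, and $\PP^p\BB$ is stable under $\Delta_1^p$ and $\Delta_2^p$.
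\end{lemma}

\begin{proof}
The $(r+1)$-fold commutator of a generator with $t$ vanishes, so that $t\PP^p\subset\PP^p$. We conclude with the identity $\Delta_i^p(P\gamma)=(Pt-tP)\gamma+P\Delta_i^p\gamma$.
\end{proof}

\section{Volume-preserving pairs and their flux}
\label{sec:pairs}

This section studies volume-preserving maps $X\mapsto Y$ where $X$ and $Y$ are functions of the jet of a vector field at a single point. We show in Section \ref{sec:methods} that every volume-preserving integrator gives rise to such a map.

\subsection{Definitions and the dimension bound}

Let $J^k$ be the space of $k$-jets of divergence-free vector fields $f$ on $\R^d$. Its coordinates are the base point $z$ and the derivatives $f^a_\alpha$ with $|\alpha|\le k$, except those with $a=1$ and $\alpha_1>0$. We write $D_a$ for the total derivatives. The linearisation of a function $g$ on $J^k$ is the row of operators $g'$ given by $g'u=\sum(\partial g/\partial f^a_\alpha)D^\alpha u^a$.

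Every row of operators with smooth coefficients is uniquely of the form $C\circ\Div+R$, where $D_1$ does not appear in the first entry of $R$. If the row annihilates all divergence-free fields, then $R=0$. Given a $d\times d$ matrix $L$, we apply this decomposition to $\Div\circ L$ and write $C=\beta(L)+\Div\circ P$, where $\beta(L)$ is a function and $P$ is a column. The function $\beta(L)$ is a linear combination, with constant coefficients, of derivatives of the coefficients of $L$. We have $\beta(I)=1$ and $\beta(P'\circ\Div)=0$ for every column $P'$. In particular, $\beta(L)$ only depends on the action of $L$ on divergence-free fields. If $L$ has order at most $r$ and preserves divergence-free fields, then
\begin{equation}\label{eq:flux}
\Div\circ(L-P\circ\Div)=\beta(L)\Div,\qquad\ord P\le r-1.
\end{equation}
Thus $\beta(L)$ is the factor by which $L$ multiplies fluxes through closed hypersurfaces.

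\begin{definition}
A volume-preserving pair of order $r$ consists of two smooth maps $X,Y$ from an open subset of $J^r$ to $\R^d$ whose total Jacobian matrices satisfy
\[
\rho:=\det DX=\det DY\ne0
\]
on a nonempty open subset of $J^{r+1}$. We define the matrices of operators of order at most $r$
\[
\xi=(DX)^{-1}X',\qquad\eta=(DY)^{-1}Y',\qquad\Theta=\eta-\xi.
\]
The flux of the pair is the function $\beta(\rho\Theta)$.
\end{definition}

For divergence-free $u$, Jacobi's formula for the derivative of a determinant gives
\begin{equation}\label{eq:first}
\rho'u=\Div(\rho\,\xi u)=\Div(\rho\,\eta u),
\end{equation}
so that $\rho\Theta$ preserves divergence-free fields. The rest of the section is devoted to the following result.

\begin{theorem}\label{thm:pairs}
Let $\Lambda=(2r+4)^{3r+6}$. If there is a volume-preserving pair of order $r$ whose flux is not identically zero, then $d\le\Lambda^{4^{r+2}}$.
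\end{theorem}

To use Section \ref{sec:operators}, we need a field of coefficients. Call a subset of the infinite jet space basic if it is the preimage of an open subset of some $J^k$. By Zorn's lemma, there is a maximal family $\mathfrak U$ of nonempty basic sets that is stable under finite intersections and contains the set where the flux is defined and nonzero. Let $K$ be the ring of smooth functions of finitely many coordinates, defined on a member of $\mathfrak U$, modulo equality on a member of $\mathfrak U$. If $g\ne0$ in $K$, the set $\{g\ne0\}$ meets every member of $\mathfrak U$, so that it belongs to $\mathfrak U$. Hence $K$ is a field. The operations $D_a$ and $g\mapsto g'$ are well defined on $K$, and the flux is a nonzero element of $K$.

\subsection{The second variation}

Let $E_1,E_2\in\DD^d$ be nonzero columns of orders $e_1,e_2$ with $\Div\circ E_i=0$. We set $u_i=E_iw_i$, $\xi_i=\xi u_i$ and $\eta_i=\eta u_i$. The derivation $\delta_ig=g'u_i$ commutes with the $D_a$, because $u_i$ is divergence-free. We let it act by zero on $w_1,w_2$, and on operators through their coefficients. We use the summation convention and the notation $v\tri v'=v^aD_av'$ and $[v,v']=v\tri v'-v'\tri v$.

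\begin{lemma}\label{lem:second}
\begin{enumerate}[label=(\roman*)]
\item We have $T^\xi:=(\delta_1\xi)u_2+\xi_2\tri\xi_1=(\delta_2\xi)u_1+\xi_1\tri\xi_2$, and similarly for $T^\eta$.
\item If $\rho'E_1=\rho'E_2=0$, then $T=\rho(T^\eta-T^\xi)$ satisfies
\[
\Div T=D_aD_b\big(\rho\,\eta_1^a\eta_2^b-\rho\,\xi_1^a\xi_2^b\big).
\]
\item If a $d\times d$ matrix $S$ satisfies $SE_2=0$, then $(\delta_1S)u_2\in(S\DD^d)\BB$. The same holds with the indices exchanged.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The second derivative $(\delta_1X')u_2$ is symmetric in the indices $1$ and $2$. Since $X'=DX\,\xi$ and $\delta_1DX=D(DX\,\xi_1)$, it equals $D^2X(\xi_1,\xi_2)+DX\,T^\xi$.

(ii) We apply $\delta_1$ to the identity $\Div\circ\,\rho\Theta=C\circ\Div$ and evaluate on $u_2$. As $\delta_1\rho=0$, we get $\Div(\rho(\delta_1\Theta)u_2)=0$. Moreover $\Div(\rho\xi_2)=0$ by \eqref{eq:first}, so that $\rho\,\xi_2\tri\xi_1=D_b(\rho\,\xi_2^b\xi_1)$. The same holds for $\eta$.

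(iii) Applying $\delta_1$ to $Su_2=0$ gives $(\delta_1S)u_2=-S(\delta_1u_2)$.
\end{proof}

\subsection{The ranks of the linearisation}

We bound the ranks of $\xi$ and $\eta$ above order $j$ by descending induction on $j$. Let $N_k=\Lambda^{4^{k+1}-4}$. The first step shows that the terms of order $j$ of $\xi$ and $\eta$ agree, up to a sign and a matrix of small rank.

\begin{lemma}\label{lem:sign}
Let $0\le j\le r$ and $k=r-j$. Assume that $\rk_l(\xi)+\rk_l(\eta)\le N_{r-l}$ for $j\le l\le r$. Then there is a sign $\varepsilon=\pm1$ such that $\rk_{j-1}(\eta-\varepsilon\xi)\le\Lambda^{4^{k+2}-11}$.
\end{lemma}

\begin{proof}
For $j\le l\le r$, write $\xi=S_l^\xi+L_l^\xi$ and $\eta=S_l^\eta+L_l^\eta$, where $L_l^\xi,L_l^\eta$ have order at most $l$ and $\rk S_l^\xi+\rk S_l^\eta\le N_{r-l}$. We take $S_r^\xi=S_r^\eta=0$. Let $\PP_l$ be the module generated by the columns of $\rho S_{l'}^\xi$ and $\rho S_{l'}^\eta$ for $l'\ge l$. These modules decrease with $l$, and $\rk\PP_l\le(r+1)N_{r-l}$.

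Let $\EE\subset\DD^d$ be the common kernel of $\Div$, $\rho'$ and all the $S_l^\xi,S_l^\eta$. Its corank is at most $2+(r+1)N_k$, which is at most $G_k:=\Lambda^{4^{k+2}-12}$. A nonzero polynomial over $K$ cannot vanish on all of $\R^d$. By Lemma \ref{lem:symbols}, we can thus choose $p\in\R^d$ with two properties. First, the vectors $\sigma(E)(p)$ with $E\in\EE$ span a subspace $U\subset K^d$ of codimension at most $G_k$. Second, the matrices
\[
x=\sigma_j(L_j^\xi)(p),\qquad y=\sigma_j(L_j^\eta)(p)
\]
satisfy $\rk(y\pm x)=\rk\sigma_j(L_j^\eta\pm L_j^\xi)$.

Take $E_1,E_2\in\EE$, and set $v_i=\sigma(E_i)(p)$ and $n_i=j+e_i$. With $T$ as in Lemma \ref{lem:second}, define
\[
\tau=\big((\Delta_1^p-\Delta_2^p)^{n_1+n_2}T\big)\big|_{w_1=1}\in\DD^d.
\]
As $\xi_i$ and $\eta_i$ have order at most $n_i$ in $w_i$, Lemma \ref{lem:second}(ii) gives
\begin{equation}\label{eq:tau}
\Div\circ\,\tau=(-1)^{n_2}(n_1+n_2)!\;D_aD_b\circ\rho\,\big((yv_1)^a(yv_2)^b-(xv_1)^a(xv_2)^b\big).
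\end{equation}

We claim that
\begin{equation}\label{eq:levels}
\tau\in\PP^p_{j+i}+\DD^d_{2i},\qquad0\le i\le k.
\end{equation}
Indeed, use the first expression of $T^\xi$ and $T^\eta$ in Lemma \ref{lem:second}(i), together with (iii). This shows that $T$ is congruent modulo $\PP_{j+i}\BB$ to an expression of order at most $n_2+i$ in $w_2$. The second expression shows that $T$ is also congruent to an expression of order at most $n_1+i$ in $w_1$. Now consider a term $(\Delta_1^p)^{m_1}(\Delta_2^p)^{m_2}T$ with $m_1+m_2=n_1+n_2$, and apply Lemma \ref{lem:commutators}. If $m_1>n_1+i$, this term lies in $\PP^p_{j+i}\BB$. Otherwise $m_2\ge n_2-i$, and it is congruent modulo $\PP^p_{j+i}\BB$ to an expression of order at most $2i$ in $w_2$. This proves \eqref{eq:levels}.

Let $\tau_i\in\DD^d_{2i}$ satisfy $\tau-\tau_i\in\PP^p_{j+i}$. We have $\tau_k=\tau$ and $\tau_{i+1}-\tau_i\in\PP^p_{j+i}\cap\DD^d_{2i+2}$. Therefore
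\[
\Div\circ(\tau-\tau_0)\in\NN:=\sum_{i=0}^{k-1}\Div\circ\,(\PP^p_{j+i}\cap\DD^d_{2i+2}),
\]
and $\NN$ does not depend on $E_1,E_2$. Since $4(2r+2)!(r+1)^2\le\Lambda$, the bound of Proposition \ref{prop:count} for $\NN$ is at most the largest of the numbers $(\Lambda N_{k-i})^{4^{i+1}}$, none of which exceeds $G_k$. We obtain spaces $\cA,\QQ$ with $\dim\cA+\dim\QQ\le G_k$.

We identify $K^d$ with the linear forms in $K[p]$. The operator $\Div\circ\,\tau_0$ has order at most one, so that \eqref{eq:tau} yields
\[
(yv_1)(yv_2)-(xv_1)(xv_2)\in\QQ+\cA K[p].
\]
By bilinearity, this holds for all $v_1,v_2\in U$, and it remains true over an algebraic closure of $K$. Let $\alpha_\pm\colon U\to K^d/\cA$ be induced by $y\pm x$. Taking $v_1=v_2=v$, we see that all the products $(\alpha_-v)(\alpha_+v)$ lie in a space of dimension at most $\dim\QQ$. A nonzero product of two linear forms determines its factors up to scalars and order. Hence, if $\alpha_+$ and $\alpha_-$ are both nonzero, these products form a set of projective dimension at least $\rk\alpha_--1$, and $\rk\alpha_-\le\dim\QQ$.

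In all cases, one of the maps $\alpha_\pm$ has rank at most $\dim\QQ$. Thus $\rk\sigma_j(L_j^\eta-\varepsilon L_j^\xi)\le2G_k$ for some sign $\varepsilon$. Lemma \ref{lem:peeling} gives $\rk_{j-1}(\eta-\varepsilon\xi)\le N_k+2(r+1)G_k\le\Lambda G_k$.
\end{proof}

The second step shows that such an agreement is only possible between matrices of small rank, unless $\Theta$ itself has small rank.

\begin{lemma}\label{lem:bracket}
Let $0\le j\le r$, $m\ge1$, $\varepsilon=\pm1$ and $\theta=\eta-\varepsilon\xi$. If $\rk_j(\xi)\le m$ and $\rk_{j-1}(\theta)\le m$, then
\[
\rk_{j-1}(\xi)+\rk_{j-1}(\eta)\le\Lambda m\qquad\text{or}\qquad\rk\Theta\le\Lambda m.
\]
\end{lemma}

\begin{proof}
Write $\xi=S^\xi+L^\xi$ with $\rk S^\xi\le m$ and $\ord L^\xi\le j$. Suppose that $\theta=S+L$, with $\rk S\le n$ for some $n\ge m$, and $\ord L\le l$ for some $l\le j-1$. Initially $n=m$ and $l=j-1$. Let $\PP=S\DD^d$, and let $\EE$ be the common kernel of $\Div$, $S^\xi$ and $S$, whose corank is at most $3n$. For $E_1,E_2\in\EE$ and $\theta_i=\theta u_i$, Lemma \ref{lem:second}(i) gives
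\begin{equation}\label{eq:MC}
(\delta_1\theta)u_2-(\delta_2\theta)u_1=(1-\varepsilon)[\xi_1,\xi_2]+\varepsilon[\xi_1,\theta_2]+\varepsilon[\theta_1,\xi_2]+[\theta_1,\theta_2].
\end{equation}
We apply $(\Delta_2^q)^{l+1+e_2}(\Delta_1^p)^{j+e_1}$ to this identity, where $p,q\in\R^d$.

Modulo $\PP\BB$, the left-hand side of \eqref{eq:MC} is the sum of a term of order at most $l+e_2$ in $w_2$ and a term of order at most $l+e_1$ in $w_1$. Its image thus lies in $(\PP^p)^q\BB$. On the right-hand side, $\xi_i$ and $\theta_i$ have orders at most $j+e_i$ and $l+e_i$ in $w_i$. If $\varepsilon=-1$ and $l=j-1$, only the term $2\,\xi_1\tri\xi_2$ survives. If $\varepsilon=1$, only $\xi_1\tri\theta_2$ survives, together with $-\xi_2\tri\theta_1$ when $l=j-1$. Set
\[
\bar\xi_1=\sigma_j(L^\xi)(p)\,\sigma(E_1)(p),\qquad\bar\xi_2=\sigma_j(L^\xi)(q)\,\sigma(E_2)(q),
\]
and define $\bar\theta_1,\bar\theta_2$ in the same way from $\sigma_l(L)$. Setting $w_1=1$, we find that the vector
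\begin{equation}\label{eq:vector}
\begin{cases}
(q\cdot\bar\xi_1)\,\bar\xi_2&\text{if }\varepsilon=-1,\ l=j-1,\\
(q\cdot\bar\xi_1)\,\bar\theta_2-\mathbf 1_{l=j-1}(p\cdot\bar\xi_2)\,\bar\theta_1&\text{if }\varepsilon=1,\ l\ge0,
\end{cases}
\end{equation}
lies in $(\PP^p)^q\cap K^d$. This space has dimension at most $(r+1)^2n$.

Assume that $\rk\sigma_j(L^\xi)>3n$. By Lemma \ref{lem:symbols}, we can fix $E_1$ and $p$ with $\bar\xi_1\ne0$. We then fix a generic $q$, so that $q\cdot\bar\xi_1\ne0$, the symbols have their generic rank at $q$, and the vectors $\sigma(E_2)(q)$ span a subspace of codimension at most $3n$. Let $\lambda=r+3$, so that $3n+(r+1)^2n+1\le\lambda^2n$. Letting $E_2$ vary in \eqref{eq:vector}, we obtain $\rk\sigma_j(L^\xi)\le\lambda^2n$ in the first case. In the second case we obtain $\rk\sigma_l(L)\le\lambda^2n$, and Lemma \ref{lem:peeling} gives $\rk_{l-1}(\theta)\le\lambda^3n$.

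If $\varepsilon=1$, we repeat the argument with $(l-1,\lambda^3n)$ in place of $(l,n)$, as long as $l\ge0$ and $\rk\sigma_j(L^\xi)>3n$. There are at most $r$ steps. For either sign, we conclude that $\rk\Theta\le\lambda^{3r}m$ or $\rk\sigma_j(L^\xi)\le\lambda^{3r+2}m$. In the latter case, Lemma \ref{lem:peeling} gives $\rk_{j-1}(\xi)\le\lambda^{3r+3}m$, while $\rk_{j-1}(\eta)\le\rk_{j-1}(\xi)+m$. The result follows as $\lambda^{3r+4}\le\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pairs}]
The assumption of Lemma \ref{lem:sign} holds for $j=r$. If it holds for some $j\ge0$, Lemmas \ref{lem:sign} and \ref{lem:bracket} show that $\rk_{j-1}(\xi)+\rk_{j-1}(\eta)\le N_{r-j+1}$ or $\rk\Theta\le N_{r-j+1}$. We continue in the first case and stop in the second. Either way, we obtain
\[
\rk_l(\rho\Theta)\le N_{r-l},\qquad-1\le l\le r.
\]
Choose matrices $L_l$ of order at most $l$ with $\rk(\rho\Theta-L_l)\le N_{r-l}$, where $L_{-1}=0$ and $L_r=\rho\Theta$. Let $P$ be given by \eqref{eq:flux} for the matrix $\rho\Theta$. For $0\le l\le r$, let $\PP_l$ be generated by the columns of $L_l-L_{l-1}$, together with $P$ if $l=r$. Then $\rk\PP_l\le3N_{r-l+1}$, and \eqref{eq:flux} shows that
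\[
\beta(\rho\Theta)D_a\in\sum_{l=0}^r\Div\circ\,(\PP_l\cap\DD_l^d),\qquad a=1,\dots,d.
\]
As the flux is nonzero, these $d$ operators of order one have independent symbols. Proposition \ref{prop:count} gives $d\le\max_l(\Lambda N_{r-l+1})^{2^l}\le\Lambda^{4^{r+2}}$.
\end{proof}

\section{Numerical preservation of volume on manifolds}
\label{sec:methods}

\subsection{Integrators with finitely many stages}

Let $\MM$ be a smooth manifold without boundary, of dimension $d\ge2$, with a volume form $\mu$. We consider the differential equation
\[
y'(t)=F(y(t)),\qquad\Div(F)=0,
\]
where $d(\iota_F\mu)=\Div(F)\mu$. We write $J^r\MM$ for the bundle of $r$-jets of vector fields and $j^r_zF$ for the jet of $F$ at $z$.

\begin{definition}\label{def:method}
A method of type $(s,r)$ is a scheme $y_{n+1}=\Phi_h(y_n)$ of the form
\begin{equation}\label{eq:method}
\begin{aligned}
Z_i&=\Psi_i(h,x,j^r_{Z_1}F,\dots,j^r_{Z_s}F),\qquad i=1,\dots,s,\\
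\Phi_h(x)&=\Psi_0(h,x,j^r_{Z_1}F,\dots,j^r_{Z_s}F).
\end{aligned}
\end{equation}
The $\Psi_i$ are smooth $\MM$-valued maps that do not depend on $F$. They are defined on a neighbourhood in $\R\times\MM\times(J^r\MM)^s$ of the points $(0,x,\zeta,\dots,\zeta)$ with $\zeta$ based at $x$, and they satisfy $\Psi_i(0,x,\cdot)=x$. We require the consistency condition $\partial_h\Phi_h|_{h=0}=F$ for divergence-free $F$. The method is volume-preserving if $\Phi_h^*\mu=\mu$ for all divergence-free $F$ and all small $h$.
\end{definition}

The stages $Z_i$ are the solutions near $x$ given by the implicit function theorem. The smallness of $h$ is understood locally uniformly in $x$ and in $F$, for the $C^\infty$ topology.

\begin{ex}
The definition covers explicit and implicit Runge-Kutta methods, their partitioned, multiderivative and aromatic versions, exponential Rosenbrock methods, and the Runge-Kutta-Munthe-Kaas and Crouch-Grossman methods \cite{Iserles00}. It also covers the preprocessed Lie-Runge-Kutta methods of \cite{Busnot26}, where $r$ is at most the largest number of edges entering a vertex of the planar aromatic trees involved. It does not cover schemes that use integrals of $F$ or a splitting of $F$ supplied by the user.
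\end{ex}

We can now state the main result of the paper.

\begin{theorem}\label{thm:main}
Let $\MM$ be a manifold of dimension $d\ge2$ with a volume form.
\begin{enumerate}[label=(\roman*)]
\item Every volume-preserving method of type $(s,r)$ on $\MM$ satisfies
\[
d\le(2r+4)^{(3r+6)4^{r+2}}.
\]
In particular, $r\ge(\frac12-o(1))\log_2\log_2d$ as $d\to\infty$, uniformly in $\MM$ and $s$.
\item There is a volume-preserving method of type $(1,r)$ on $\MM$ with $r\le6\log_2\log_2d+39$.
\item On a compact simple Lie group with its Haar measure, there is a volume-preserving method of type $(1,r)$ with $r\le2\log_2\log_2d+O(1)$. It is equivariant under right translations, and one step is a product of three group exponentials.
\item On $\R^d$ with its standard volume, there is a volume-preserving method of type $(1+\binom d2,r)$ with $r\le\lceil\log_2\log_2d\rceil+3$.
\end{enumerate}
\end{theorem}

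\begin{remark}
Taking adjoints and compositions does not increase $r$. By the composition technique of \cite[Sect.\ II.4]{Hairer06}, the bounds on $r$ in (ii)--(iv) thus hold for every order of convergence, with the number of stages multiplied by a factor that only depends on this order.
\end{remark}

\subsection{Reduction to a single stage}

Part (i) of Theorem \ref{thm:main} follows from Theorem \ref{thm:pairs} and the next proposition.

\begin{proposition}
If there is a volume-preserving method of type $(s,r)$ on $\MM$, then there is a volume-preserving pair of order $r$ in dimension $d$ whose flux is not identically zero.
\end{proposition}

\begin{proof}
We work in a chart around a point $x_0$ where $\mu=dz^1\wedge\dots\wedge dz^d$, with divergence-free fields supported in a fixed ball. We take $(h,x,F)$ near $(0,x_0,0)$. The maps $x\mapsto Z_i(x)$ are then local diffeomorphisms, and we set $X_i=Z_i^{-1}$ and $Y_i=\Phi_h\circ X_i$.

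We first find a stage with nonzero flux. Vary $F$ in the direction $u$ in the $i$-th jet argument of \eqref{eq:method} only. The variation of $\Phi_h(x)$ is a linear function of $j^r_{Z_i(x)}u$, which we denote $\dot\Phi_i(u)(x)$. Thus
\[
L_iu=\det(DX_i)\,(DY_i)^{-1}\big(\dot\Phi_i(u)\circ X_i\big)
\]
defines a matrix $L_i$ of differential operators, which vanishes for $h=0$. By consistency, $\partial_h\sum_iL_i|_{h=0}$ is the identity on divergence-free fields. It follows that
\begin{equation}\label{eq:total}
\sum_{i=1}^s\beta(L_i)(Z_i(x))=h+O(h^2).
\end{equation}
Fix a small $h\ne0$ and an open neighbourhood of $(x_0,0)$ on which \eqref{eq:total} is nonzero. Choose in it a point $(x_1,F_1)$ where the number of distinct stages is maximal. Distinct stages remain distinct near $(x_1,F_1)$. By maximality, equal stages remain equal there. By \eqref{eq:total}, one class $I\subset\{1,\dots,s\}$ of equal stages, located at a point $z_1$, satisfies $\beta(\sum_{i\in I}L_i)(z_1)\ne0$ for $F=F_1$.

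We now freeze the vector field at the other stages. Fix $i_0\in I$, and let $\zeta\in J^r$ be a jet close to $j^r_{z_1}F_1$, with base point $z$. In \eqref{eq:method}, replace the $i$-th jet by $\zeta$ if $i\in I$ and by $j^r_{Z_i}F_1$ otherwise. As $h$ is small, the equations
\[
z=\Psi_{i_0},\qquad Z_i=\Psi_i\quad(i\notin I)
\]
determine $x$ and the $Z_i$, $i\notin I$, as smooth functions of $\zeta$. We set $X(\zeta)=x$ and $Y(\zeta)=\Psi_0$.

Let $F=F_1+u$, where $u$ is small, divergence-free, and supported in a small ball around $z_1$ that avoids the other stages. The stages of this field solve the above equations with $\zeta=j^r_zF$ and $z=Z_{i_0}(x)$. Hence, for $z$ near $z_1$,
\begin{equation}\label{eq:pair}
X(j^r_zF)=X_{i_0}(z),\qquad Y(j^r_zF)=\Phi_h(X(j^r_zF)),
\end{equation}
and $\det DX=\det DY\ne0$ at $j^{r+1}_zF$. These jets fill a neighbourhood of $j^{r+1}_{z_1}F_1$ in $J^{r+1}$. Indeed, a divergence-free polynomial field $u$ can be localised by cutting off a primitive of $\iota_u\mu$. Thus $(X,Y)$ is a volume-preserving pair. Finally, linearising \eqref{eq:pair} at $F_1$ gives $\rho\Theta u=\sum_{i\in I}L_iu$ near $z_1$ for divergence-free $u$. The flux of the pair is therefore nonzero at the jet of $F_1$ at $z_1$.
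\end{proof}

\section{Exactly volume-preserving methods from two vector fields}
\label{sec:construction}

This section proves parts (ii)--(iv) of Theorem \ref{thm:main}. We write $\exp(tA)$ for the flow of a vector field $A$ and $A[w]$ for its action on a function $w$.

\subsection{Correction of the Lie-Euler method}

\begin{definition}
Let $A,B$ be divergence-free vector fields. Their brackets of depth zero are $A$ and $B$, and the depth of $[U,V]$ is one plus the larger of the depths of $U$ and $V$. The pair $(A,B)$ is $k$-generating if its brackets of depth at most $k$ span every tangent space.
\end{definition}

We use two identities. First, if $U$ and $V$ are divergence-free, then
\begin{equation}\label{eq:move}
\Div(w[U,V])=[U,V][w]=\Div(V[w]\,U-U[w]\,V).
\end{equation}
Second, the map $(t,z)\mapsto\exp(tA)z$ pulls $\mu$ back to $\mu+dt\wedge\iota_A\mu$. Hence, for a function $a$ and a map $\psi$, the map $z\mapsto\exp(a(z)A)\psi(z)$ pulls $\mu$ back to
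\begin{equation}\label{eq:slide}
\psi^*\mu+da\wedge\psi^*(\iota_A\mu).
\end{equation}
The essential point is that \eqref{eq:slide} is affine in $a$.

\begin{proposition}\label{prop:onestage}
If $\MM$ has a $k$-generating pair, it has a volume-preserving method of type $(1,2k+1)$.
\end{proposition}

\begin{proof}
Let $\psi_h(z)=\mathrm{Exp}_z(hF(z))$ be the Euler method for the geodesic exponential of a fixed connection. Cartan's formula gives $\partial_t\psi_t^*\mu=d\omega_t$, where
\[
\omega_t(v_2,\dots,v_d)=\mu(\partial_t\psi_t,D\psi_tv_2,\dots,D\psi_tv_d),\qquad\omega_0=\iota_F\mu.
\]
Define vector fields $W$ and $\tilde B$ by
\[
\iota_W\mu=\int_0^h(\omega_t-\omega_0)\,dt,\qquad\iota_{\tilde B}\mu=\psi_h^*(\iota_B\mu).
\]
Their values at $z$ are smooth functions of $(h,j^1_zF)$. In particular, the integral does not involve $F$ at any other point. We have $W=O(h^2)$, $\tilde B=B+O(h)$ and $\Div(\tilde B)=0$. For divergence-free $F$, we also have $\psi_h^*\mu=(1+\Div(W))\mu$.

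The brackets $V_\tau$ of depth at most $k$ of $(A,\tilde B)$ depend on $j^{k+1}F$, and they span the tangent space for small $h$. Write $W=\sum_\tau w_\tau V_\tau$, with the coefficients $w_\tau$ of least Euclidean norm. These are smooth functions of $(h,j^{k+1}F)$. Each application of \eqref{eq:move} lowers the depth of a bracket and differentiates its coefficient once. After $k$ rounds, we obtain smooth functions $a,b$ of $(h,j^{2k+1}F)$, of size $O(h^2)$, such that
\[
\Div(W)=A[a]+\tilde B[b].
\]
We define the method by
\begin{equation}\label{eq:scheme}
Z=\exp(-a(Z)A)\,x,\qquad\Phi_h(x)=\exp(-b(Z)B)\,\psi_h(Z).
\end{equation}
It is consistent. By \eqref{eq:slide}, the Jacobian of $Z\mapsto x$ is $1+A[a]$ and the Jacobian of $Z\mapsto\Phi_h(x)$ is $1+\Div(W)-\tilde B[b]$. They are equal, so that $\Phi_h$ preserves volume.

To meet the normalisation $\Psi_0(0,x,\cdot)=x$, we start the Euler step at the point $\exp(-a(Z)A)x$ and parallel transport $F(Z)$ there along the short geodesic. This does not change the solution of \eqref{eq:scheme}.
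\end{proof}

The only implicit unknown in \eqref{eq:scheme} is the scalar $a(Z)$. It remains to find $k$-generating pairs with $k$ of order $\log\log d$.

\subsection{General manifolds}

Together with Proposition \ref{prop:onestage}, the following result proves Theorem \ref{thm:main}(ii).

\begin{proposition}
A generic pair of divergence-free vector fields on $\MM$ is $k$-generating for $k=16+3\lceil\log_2\log_2d\rceil$.
\end{proposition}

\begin{proof}
Let $k_i=16+3i$ and $n_i=4\cdot2^{2^i}$, so that $n_{i+1}=n_i^2/4$. Consider the $k_i$-jets at $0\in\R^d$ of pairs of divergence-free fields. Let $\Sigma_i$ be the algebraic set of jets whose brackets of depth at most $k_i$ span fewer than $\min(d,n_i)$ dimensions at $0$. We show by induction that $\Sigma_i$ has codimension greater than $d$.

We use two remarks. First, a homogeneous polynomial map $Q_0$ from a proper subspace of $\R^d$ to $\R^d$ extends to a homogeneous divergence-free field. Indeed, assume that the subspace lies in $\{z^d=0\}$, extend $Q_0$ independently of $z^d$, and subtract $z^d\Div(Q_0)\partial_d$. Second, if $n\le\min(d,N/2)$, the families of $N$ vectors of $\R^d$ of rank less than $n$ have codimension $(N-n+1)(d-n+1)>d$.

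The set $A(0)=B(0)=0$ has codimension $2d$, so that by symmetry we may assume $A(0)\ne0$. Add to $B$ a homogeneous field $Q$ of degree $l$. This changes $\ad_A^lB(0)$ by $D^lQ(A(0),\dots,A(0))$ and does not change $\ad_A^{l'}B(0)$ for $l'<l$. The linear map $B\mapsto(\ad_A^lB(0))_{1\le l\le16}$ is thus onto, and the claim for $\Sigma_0$ follows.

Assume the claim for $\Sigma_i$. If $n_i\ge d$, there is nothing to prove. Otherwise, the complement of $\Sigma_i$ is covered by finitely many Zariski open sets on which given brackets $V_1,\dots,V_{n_i}$ of depth at most $k_i$ are independent at $0$, with $V_1=A$ up to symmetry. Consider the $n_i(n_i+1)/2$ brackets
\[
[V_l,[V_{l'},\ad_A^{k_i+1}B]],\qquad l\le l',
\]
of depth $k_{i+1}$. Adding to $B$ a homogeneous field $Q$ of degree $k_{i+1}$ changes the $V_l$ by $O(|z|^3)$. It thus changes the values of these brackets at $0$ by $D^{k_{i+1}}Q(V_l,V_{l'},A,\dots,A)$. By the first remark, these changes are arbitrary, and the second remark gives the claim for $\Sigma_{i+1}$.

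Take $i=\lceil\log_2\log_2d\rceil$, so that $n_i\ge d$ and $k_i=k$. Consider a closed ball in a chart where $\mu$ is standard. We perturb a given pair by localised divergence-free polynomial pairs of degree at most $k$. The map that sends a point of the ball and a perturbation to the resulting $k$-jet is a submersion. As $\Sigma_i$ has codimension greater than $d$, almost every perturbation avoids it on the whole ball. The pairs that are $k$-generating on the ball therefore form a dense open set, and we conclude by Baire's theorem.
\end{proof}

\subsection{Compact simple Lie groups}

On a compact Lie group, right-invariant vector fields are divergence-free and their flows are given by the group exponential. If we take $A,B$ right-invariant and $\psi_h$ the Lie-Euler method, then \eqref{eq:scheme} is an equivariant method with three exponentials. Theorem \ref{thm:main}(iii) is thus a consequence of the following result.

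\begin{proposition}
Every compact simple Lie algebra $\mathfrak g$ of dimension $d$ is spanned by the brackets of depth at most $\log_2\log_2d+O(1)$ of two elements.
\end{proposition}

\begin{proof}
The condition on the pair is Zariski open, so that we may complexify $\mathfrak g$. Every semisimple Lie algebra is generated by two elements \cite{Kuranishi51}. We may therefore assume that $\mathfrak g$ is classical of large rank $\ell$. Number the simple roots $\alpha_i$ so that the first $\ell-1$ generate $\mathfrak{sl}_\ell$, and let $m=\lfloor\ell/3\rfloor$. We cut the matrices of $\mathfrak{sl}_{3m}\subset\mathfrak{sl}_\ell$ into blocks of size $m$, and write $E_{ij}(u)$ for the matrix with the single block $u$ in position $(i,j)$. By \cite{Klep16}, there are two $m\times m$ matrices $x,y$ whose words of length $2\lceil\log_2m\rceil$ span all $m\times m$ matrices. With root vectors $e_{\pm\alpha_i}$, set
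\[
B=E_{12}(I)+E_{23}(I)+E_{31}(I)+E_{21}(x)+E_{32}(y)+\sum_{i=3m}^\ell(e_{\alpha_i}+e_{-\alpha_i}).
\]
Let $A$ be generic among the elements of the Cartan subalgebra that commute with the three diagonal blocks. The summands of $B$, of which there are at most eleven, are eigenvectors of $\ad_A$ with distinct eigenvalues. Each of them is thus a combination of the $\ad_A^iB$ with $i\le10$.

For distinct $i,j,l$, we have $[E_{ij}(u),E_{jl}(v)]=E_{il}(uv)$. We obtain all the $E_{ij}(x)$ and $E_{ij}(y)$ with $i\ne j$ at bounded depth, and each further round of brackets doubles the length of the available words. We thus reach all off-diagonal blocks, and then $\mathfrak{sl}_{3m}$, at depth $\log_2\log_2m+O(1)$. A bounded number of rounds adds the at most two missing rows and columns of $\mathfrak{sl}_\ell$.

Finally, grade $\mathfrak g$ by the coefficient of $\alpha_\ell$. The parts of degree $\pm1$ are the standard representation of $\mathfrak{sl}_\ell$, its symmetric or exterior square, or their duals. They are obtained from the extreme weight vectors $e_{\pm\alpha_\ell}$ in two rounds, and one more round gives $\mathfrak g$.
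\end{proof}

\subsection{Euclidean spaces}

In $\R^d$ the pair can be chosen explicitly. We follow the polynomial models of free nilpotent Lie algebras \cite{Grayson90}, with Lazard's elimination \cite{Reutenauer93} ordered by depth instead of length.

\begin{proposition}\label{prop:euclid}
There is a $k$-generating pair on $\R^d$ with $k=\lceil\log_2\log_2d\rceil+3$ that consists of polynomial vector fields with polynomial flows.
\end{proposition}

\begin{proof}
We define sets of formal brackets, starting from $S_0=\{A,B\}$. Given $S_{i-1}$, choose $v_i\in S_{i-1}$ of least depth and let
\[
S_i=\{\ad_{v_i}^mv:\ v\in S_{i-1}\setminus\{v_i\},\ m\ge0\}.
\]
The depth of $v_i$ is nondecreasing in $i$. Let $c_l$ be the number of $v_i$ of depth $l$. A direct enumeration gives $(c_0,c_1,c_2,c_3)=(2,1,2,6)$. Once all elements of smaller depth are eliminated, the $c_l$ elements of depth $l$ are present together, and any two of them produce a bracket of depth $l+1$. Hence $c_{l+1}\ge\binom{c_l}2\ge c_l^2/3$ and $c_l\ge3\cdot2^{2^{l-3}}$ for $l\ge3$. In particular, $v_1,\dots,v_d$ have depth at most $k$.

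For $v\in S_i$, we define a vector field $\pi_i(v)$ in the variables $z^{i+1},\dots,z^d$ by $\pi_d=0$ and
\[
\pi_{i-1}(v_i)=\partial_i,\qquad\pi_{i-1}(v)=\sum_{m\ge0}\frac{(z^i)^m}{m!}\,\pi_i(\ad_{v_i}^mv)\quad(v\ne v_i).
\]
All sums are finite. We realise $A$ and $B$ as $\pi_0(A)$ and $\pi_0(B)$. Their $l$-th components are polynomials in $z^1,\dots,z^{l-1}$, so that they are divergence-free and have polynomial flows. By induction on $i$, the realisation of $v\in S_i$ coincides with $\pi_i(v)$ on $\{z^1=\dots=z^i=0\}$. Therefore $v_i(0)=\partial_i$. Give $z^i$ a weight equal to the length of $v_i$. Then $A$ and $B$ are homogeneous of weight $-1$, and the polynomial $\det(v_1,\dots,v_d)$ has weight zero. It is thus equal to one everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(iv)]
In $\R^d$, the identity \eqref{eq:move} comes from
\[
w[U,V]=V[w]\,U-U[w]\,V+\partial_j\big(w(V^iU^j-U^iV^j)\big)\partial_i .
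\]
We expand $F$ in the frame $v_1,\dots,v_d$ of Proposition \ref{prop:euclid} and apply this identity in $k$ rounds. We obtain
\[
F=aA+bB+\sum_{i<j}\big(\partial_j(H_{ij})\,\partial_i-\partial_i(H_{ij})\,\partial_j\big),
\]
where $a,b$ depend on $j^kF$ and the $H_{ij}$ depend on $j^{k-1}F$. Each term of the sum is Hamiltonian in two variables, so that the implicit midpoint rule preserves volume for it, as in \cite{Feng95}. It also follows that $A[a]+B[b]=0$ for divergence-free $F$. We integrate $aA+bB$ by
\[
Z=\exp(ha(Z)A)\,x,\qquad y=\exp(hb(Z)B)\exp(ha(Z)A)\,x.
\]
By \eqref{eq:slide}, the Jacobians of $Z\mapsto x$ and $Z\mapsto y$ are $1-hA[a]$ and $1+hB[b]$, which are equal. The composition of these $1+\binom d2$ maps is the required method.
\end{proof}

\begin{ex}
For $d=3$, the construction gives $A=\partial_1$ and $B=\partial_2+z^1\partial_3$, which are $1$-generating. With $F=f^i\partial_i$ and $w=f^3-z^1f^2$, we find
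\[
a=f^1+B[w],\qquad b=f^2-A[w],\qquad H_{12}=-w,\qquad H_{13}=-z^1w,\qquad H_{23}=0.
\]
More generally, two derivatives suffice for $d\le5$, three for $d\le11$, and seven for $d\le10^7$.
\end{ex}

\section{Conclusion}
\label{sec:conclusion}

We showed that exact preservation of volume on a manifold of dimension $d$ costs derivatives of order $\log\log d$, up to a constant factor. Additional stages do not improve this rate, and on compact simple Lie groups it is attained by Lie-group methods.

Several questions remain open. In $\R^d$, the ratio $r_*/\log_2\log_2d$ lies asymptotically between $1/2$ and $1$, and the gap comes from the order $2i$ in \eqref{eq:levels}. Our lower bound is informative only in very high dimension, so that the values of $r_*$ for small $d$ call for a finer analysis. We also did not study the arithmetic cost or the stability of the new methods. Finally, Proposition \ref{prop:onestage} gives an equivariant method on every unimodular Lie group whose Lie algebra is generated by two elements. We do not know whether this condition is necessary. The first undecided case is that of translation-equivariant methods in $\R^3$.

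\end{document}
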